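\documentclass[11pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{microtype}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\sL}{\mathsf L}
\newcommand{\se}{\mathsf e}
\newcommand{\tp}{^{\mathsf T}}
\newcommand{\eps}{\varepsilon}
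\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\spec}{\operatorname{spec}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\step}[1]{\par\medskip\noindent\textit{#1}}

\title{Almost-sure quenched KAM tori for two-dimensional nonlinear wave equations with a spatial white-noise potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let
\[
 H=-\Delta+\rho\xi+\infty,\qquad \rho\ne0,
\]
be the renormalized Anderson Hamiltonian on $\T^2$, where $\xi$ is spatial white noise. For an analytic nonlinearity $f(u)=\kappa u^3+O(u^5)$ with $\kappa\neq0$, we study the wave equation
\[
 u_{tt}+Hu+f(u)=0 .
\]
We prove that, for almost every realization of $\xi$, each finite set of $b$ oscillatory modes carries a Cantor family of small Gevrey invariant $b$-tori. The admissible amplitudes have asymptotically full measure, and no external parameter is used. The Fourier coefficients of $\xi$ do not decay, so the usual separation of singular sites in higher dimensions is not available. We replace it by a Wegner estimate at arbitrarily many high energies, combined with a counting lemma on the light cone. We also show that the spectrum of $H$ is almost surely simple and that any finite number of its eigenvalues have a joint density.
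\end{abstract}

\tableofcontents

\section{Introduction}
This paper concerns the two-dimensional nonlinear wave equation
\begin{equation}\label{eq:NLW}
 u_{tt}+Hu+f(u)=0,\qquad H=-\Delta+\rho\xi+\infty,\qquad
 x\in\T^2=(\R/2\pi\Z)^2 .
\end{equation}
The torus carries normalized Lebesgue measure and $\rho\in\R\setminus\{0\}$. The function $f$ is real analytic near the origin, with
\begin{equation}\label{eq:f}
 f(u)=\kappa u^3+O(u^5),\qquad\kappa\ne0 .
\end{equation}
The potential is the white noise $\xi=\sum_{m\in\Z^2}g_me_m$, where $e_m(x)=e^{im\cdot x}$. Here $g_0$ is a standard real Gaussian, the other $g_m$ are standard complex Gaussians, and they are independent except for the relation $g_{-m}=\overline{g_m}$. The symbol $+\infty$ records a renormalization: $H$ is the norm resolvent limit, as $M\to\infty$ through powers of two, of
\begin{equation}\label{eq:HM}
 H_M=-\Delta+\rho\sum_{|m|\le M}g_me_m+\rho^2\sum_{0<|m|\le M}|m|^{-2}.
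\end{equation}

Equation \eqref{eq:NLW} models a membrane on an elastic support whose stiffness fluctuates on a microscopic scale. In contrast with its one-dimensional analogue, it is a singular stochastic PDE: the product $\xi u$ has no classical meaning. The operator $H$ was constructed by Allez and Chouk \cite{AC}; see also \cite{Labbe,MO,BDM}. The Cauchy problem for the cubic wave and Schr\"odinger equations with this linear part was studied in \cite{DW,GUZ}, and an invariant Gibbs measure for the wave equation was constructed in \cite{BDZ}. Our subject is the behavior of individual solutions for all times.

KAM theory for Hamiltonian PDEs goes back to Kuksin \cite{Kuksin} and Wayne \cite{Wayne}. Wayne treated the one-dimensional wave equation with a potential drawn at random from a class of $L^2$ functions. P\"oschel \cite{Poschel} treated a fixed mass, with the amplitudes as parameters. White-noise potentials were reached recently by Dong, Jian and Yuan, first for the cubic Schr\"odinger equation \cite{DJY1} and then for the wave equation \cite{DJY2}, both on an interval. Their theorems are quenched: almost every potential admits invariant tori on every finite set of oscillatory modes. The proofs rest on the asymptotics $\lambda_n=n^2+O(n^\eps)$, which permit a Birkhoff normal form and second Melnikov conditions. On $\T^2$ the mean spacing of the eigenvalues is of order one, which is also the size of their random fluctuations, and this approach does not apply.

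In dimension two and higher, quasi-periodic solutions have been obtained by the method of Craig, Wayne and Bourgain \cite{CW,B98,B05} and by the reducibility scheme of Eliasson and Kuksin \cite{EK}. For wave equations on $\T^d$, Bourgain \cite{B05} allowed a Fourier multiplier and Wang \cite{Wang} a constant mass. Berti and Bolle allowed a multiplicative potential, with many derivatives in the forced case \cite{BB12}, and smooth and generic in the autonomous case \cite{BB20}. These works split the nearly resonant Fourier modes into well separated clusters. Smoothness of the potential is what makes different clusters interact weakly. White noise, on the other hand, couples \emph{every} pair of spatial Fourier modes with a coefficient of order one. Random potentials on lattices, as in \cite{BW}, are handled through Anderson localization, which has no counterpart at high energy on a fixed torus. To our knowledge, no KAM theorem has been proved for a white-noise potential in more than one dimension.

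To state the result, let $\lambda_1\le\lambda_2\le\cdots$ be the eigenvalues of $H$, with real orthonormal eigenfunctions $\phi_n$. Let $\cD$ be the domain of $H$ with the graph norm. For $J=\{n_1,\dots,n_b\}\subset\N$ define the twist matrix
\begin{equation}\label{eq:twist}
 (\mathcal A_J)_{ii'}=\frac{3\kappa}4(2-\delta_{ii'})\,C_{n_in_{i'}},
 \qquad C_{mn}=\int_{\T^2}\phi_m^2\phi_n^2\dd x .
\end{equation}
If all $\lambda_{n_i}$ are positive and $I\in\Pi_\eps=[\eps,2\eps]^b$ is small, put
\[
 \omega_i(I)=\bigl(\lambda_{n_i}+(\mathcal A_JI)_i\bigr)^{1/2}.
\]

\begin{theorem}[Quenched KAM tori in two dimensions]\label{thm:main}
Fix $\rho\neq0$. There is an event $\Omega_*$ of probability one, independent of $f$ and $J$, on which the eigenvalues of $H$ are simple and the following holds.

Let $f$ satisfy \eqref{eq:f}, and let $J=\{n_1,\dots,n_b\}$ be any nonempty finite set with $\lambda_{n_i}>0$ for all $i$. There are $\delta=\delta(b)>0$ and constants $\eps_0,C>0$, depending on the realization, $f$ and $J$, such that for every $0<\eps<\eps_0$ there is a compact nowhere dense set $\Pi^*_\eps\subset\Pi_\eps$ with
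\begin{equation}\label{eq:measure}
 \frac{|\Pi_\eps\setminus\Pi_\eps^*|}{|\Pi_\eps|}\le C\eps^\delta .
\end{equation}
For every $I\in\Pi^*_\eps$ the vector $\omega(I)$ is Diophantine, and there is a real function
\[
 u_I(\theta)=\sum_{i=1}^b\sqrt{I_i}\,\phi_{n_i}\cos\theta_i+\sum_{k\in\Z^b}r_ke^{ik\cdot\theta},
 \qquad
 \sum_{k\in\Z^b}e^{|k|^{1/8}}\norm{r_k}_{\cD}\le C\eps^{3/2},
\]
such that $u(t)=u_I(\theta+\omega(I)t)$ solves \eqref{eq:NLW} for every $\theta\in\T^b$.

These solutions belong to $C^\infty(\R;\cD)$, satisfy the equation in $L^2$, and fill an embedded invariant $b$-torus in $\cD\times\cD$.
\end{theorem}

\begin{remark}[Scope]
The disorder strength $\rho$ is arbitrary, and no arithmetic or high-mode condition is placed on $J$. Adding a real $V\in L^2(\T^2)$ to the potential is a Cameron--Martin shift. The theorem therefore also holds for $H+V$, in particular with any mass. Unlike the one-dimensional results \cite{DJY1,DJY2}, it does not assert analyticity or reducibility of the tori.
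\end{remark}

We describe the two new ingredients of the proof. After a Fourier expansion in $\theta$, the linearized equation is a lattice operator on $\Z^b$. Up to a small constant, its diagonal entries are the operators $H-E_k$ with $E_k=(\sigma+\omega\cdot k)^2$. The main task is to rule out long chains of neighboring sites $k$ at which $H-E_k$ is nearly singular.

The first ingredient is geometric. Eigenfunctions of $H$ with energy near $E$ are spread over the lattice points close to the circle $|j|^2=E$. We do not control this spreading, and we treat each circle as a single block. Two blocks interact appreciably only if they contain lattice points close to one another. A quadratic Diophantine condition on $\omega$ shows that very few sites of a large box are linked in this way (Lemma~\ref{lem:links}). Any other site is harmless unless $E_k$ is polynomially close to the spectrum.

The second ingredient is probabilistic. The coefficient $g_{2j}$ couples the antipodal points $\pm j$, and so it moves the eigenvalues near $|j|^2$. It has almost no effect at lower energies, because a smaller circle has no chord of length $2|j|$. This triangular structure allows us to condition successively from the highest energy downwards. The result is a Wegner estimate for any number of energies (Proposition~\ref{prop:wegner}), which excludes the remaining chains almost surely.

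These facts start a multiscale analysis in the variable $k$ alone. Here we follow the strategy of Bourgain \cite{B05}, to whom the use of Cartan's estimate, the elimination of the shift $\sigma$ along steep lines, and the Gevrey Newton scheme are due. Polynomial Diophantine conditions for wave equations appear in \cite{B05,BB12}. Since our lattice operator has infinite-dimensional fibers, we give complete proofs.

The paper is arranged as follows. Section~2 recalls the construction of $H$ and proves high-energy spectral estimates. Section~3 establishes almost-sure nonresonance and twist. Section~4 contains the two ingredients just described. Section~5 carries out the multiscale analysis, and Section~6 constructs the tori. Section~7 discusses what remains open.

\section{Preliminaries}
We write $\norm\cdot$ for the $L^2$ norm and for operator norms. On $\Z^2$ we use the Euclidean norm. For $b$-vectors we use the maximum norm, and $Q_q=\{k\in\Z^b:|k|\le q\}$. Sobolev spaces are denoted by $\mathcal H^s$ and H\"older--Besov spaces by $C^s$.

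\subsection{The white-noise operator and its domain}
We use the exponential transform of Hairer and Labb\'e \cite{HL}, as in \cite{MO}. Put
\[
 X_M=-\rho\sum_{0<|m|\le M}|m|^{-2}g_me_m,\qquad
 Y_M=\rho g_0+\EE|\nabla X_M|^2-|\nabla X_M|^2 .
\]
Then $e^{-X_M}H_Me^{X_M}=-\Delta+\mathcal B_M$ with $\mathcal B_M=-2\nabla X_M\cdot\nabla+Y_M$. The $n$th Fourier coefficient of the stationary field $Y_{2M}-Y_M$ has variance at most
\[
 C\sum_{\substack{m+m'=n,\ m,m'\neq0\\ \max(|m|,|m'|)>M}}|m|^{-2}|m'|^{-2}
 \le CM^{-1/8}\langle n\rangle^{-2+1/7}.
\]
The last bound also holds for $\nabla X_{2M}-\nabla X_M$. By hypercontractivity and the Borel--Cantelli lemma, almost surely $X_M\to X$ in $C^{7/8}$ and $Y_M\to Y$ in $C^{-1/8}$, with errors $O(M^{-1/20})$.

Write $e^{2X}Y=c_0+\operatorname{div}\Psi$, where $c_0$ is constant and $\Psi$ is a continuous vector field. By \cite[Section~2]{MO}, the form
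\begin{equation}\label{eq:form}
 \mathfrak a[e^Xv]=\int_{\T^2}\bigl(e^{2X}|\nabla v|^2-2v\,\Psi\cdot\nabla v+c_0v^2\bigr)\dd x,
 \qquad v\in\mathcal H^1,
\end{equation}
is closed and bounded below. The associated operator is $H$. It is real and has compact resolvent, and the min--max principle gives
\begin{equation}\label{eq:weyl}
 \#\{n:\lambda_n\le E\}\le CE,\qquad E\ge1 .
\end{equation}

\begin{proposition}\label{prop:operator}
Almost surely $\cD$ embeds continuously in $C^{1/2}$, and for a sufficiently large $z>0$,
\begin{equation}\label{eq:rate}
 \norm{(H_M+z)^{-1}-(H+z)^{-1}}\le CM^{-1/20}.
\end{equation}
For real continuous $h$, no eigenfunction of $H+h$ vanishes on a nonempty open set.
\end{proposition}

\begin{proof}
Multiplication is continuous from $C^{-1/8}\times\mathcal H^{1/4}$ to $\mathcal H^{-1/4}$. Hence $\mathcal B_M$ converges, as an operator from $\mathcal H^{5/4}$ to $\mathcal H^{-1/4}$, to a limit $\mathcal B$ with error $O(M^{-1/20})$. In the opposite direction $(z-\Delta)^{-1}$ has norm $O(z^{-1/4})$. For large $z$ a Neumann series gives
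\[
 (H+z)^{-1}=e^X(z-\Delta+\mathcal B)^{-1}e^{-X}
\]
and \eqref{eq:rate}. It also gives $\cD\subset e^X\mathcal H^{7/4}\subset C^{1/2}$.

If $e^Xv$ is an eigenfunction of $H+h$, then by \eqref{eq:form} the function $v$ is a weak solution of a planar uniformly elliptic equation in divergence form. All its coefficients, including those of lower order, are real and bounded. Such equations have the unique continuation property \cite[Theorem~1.1]{Al}; see also \cite{Moench}.
\end{proof}

\subsection{High-energy spectral estimates}
Let $\Lambda(E,B)=\{j\in\Z^2:||j|^2-E|\le B\}$, and let $\pi_{E,B}$ be the Fourier projection onto this shell. Let $\chi_E$ be the spectral projection of $H$ onto $[E-1,E+1]$. We shall use the divisor bound $r_2(n)=O_a(n^a)$, valid for all $a>0$, for the number of representations of $n\geq 1$ as a sum of two squares.

\begin{proposition}[Concentration on shells]\label{prop:shell}
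Almost surely, for every $0<a<1$ and all sufficiently large dyadic $N$, the following hold with $M=N^{200}$, for all $|E|\le N^2$ and $1\le B\le N$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\max_{|m|\le M}|g_m|\le\log N$.
\item For $H'\in\{H_M,H\}$ and $v$ in the domain of $H'$,
\[
 \norm{(1-\pi_{E,B})v}\le N^aB^{-1/2}\bigl(\norm v+\norm{(H'-E)v}\bigr).
\]
\item Every eigenvalue of $H$ in $[-2N^2,2N^2]$ is within $N^{-4}$ of $\spec H_M$.
\item The rank of $\chi_E$ is at most $N^a$.
\end{enumerate}
\end{proposition}

\begin{proof}
It suffices to treat rational $a$. Part (i) is a Gaussian tail bound.

\step{Step 1: the truncated operator.}
Let $E$ be an integer and $w=|{-\Delta}-E|+N^a$, with symbol $w_j$. Let $Z$ be the compression of $w^{-1/2}\bigl(\sum_{|m|\le M}g_me_m\bigr)w^{-1/2}$ to the modes $|j|\le M^3$. The matrix $\EE Z^2$ is diagonal, with entries at most
\[
 w_j^{-1}\sum_{|j'|\le M^3}w_{j'}^{-1}
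 \le N^{-a}\sum_{0\le n\le M^6}\frac{r_2(n)}{|n-E|+1}\le N^{-a/2}.
\]
A centered Gaussian Hermitian matrix $Z$ of size $D$ satisfies $\PP(\norm Z\ge t)\le2D\exp(-t^2/(2\norm{\EE Z^2}))$ \cite[Theorem~4.1]{Tropp}. Thus almost surely $\norm Z\to0$ as $N\to\infty$, uniformly in $E$.

On the remaining modes $w^{-1/2}\le2M^{-3}$, while the truncated noise is bounded by $CM^2\log N$. The constant in \eqref{eq:HM} is $O(\log N)$. Therefore $\norm{w^{-1/2}(H_M+\Delta)w^{-1/2}}\le1/5$ for large $N$. The multiplier $(-\Delta-E-iN^a)/w$ has modulus at least $2^{-1/2}$, so
\[
 \norm{w^{1/2}v}\le2\norm{w^{-1/2}(H_M-E-iN^a)v}\le2N^{a/2}\norm v+2\norm{(H_M-E)v}.
\]
Rounding a real $E$ to an integer, we obtain (ii) for $H_M$, with $CN^{a/2}$ in place of $N^a$.

\step{Step 2: passage to the limit operator.}
For $v\in\cD$ put $v'=(H_M+z)^{-1}(H+z)v$. For $|E|\le2N^2$, \eqref{eq:rate} gives
\[
 \norm{v-v'}\le CN^{-8}(\norm v+\norm{(H-E)v}),\qquad
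 (H_M-E)v'=(H-E)v+(E+z)(v-v').
\]
This proves (ii) for $H$, and also (iii). Finally, apply (ii) with $a/4$ in place of $a$ and $B=N^{3a/4}$. It shows that $\pi_{E,B}$ is injective on the range of $\chi_E$. Since $|\Lambda(E,B)|\le N^a$, part (iv) follows.
\end{proof}

\section{Almost-sure nonresonance and twist}
We adapt the analytic zero-set argument of \cite[Section~3]{DJY1}. In two dimensions eigenvalues can cross, so the spectral data are analytic only off the crossing set. We show that this set does not disconnect the space of potentials, by the codimension-two argument used for regular potentials and domains in \cite{Teytel,PS,Nersesyan}.

\subsection{Deformation of the potential}
Fix a realization for which Proposition~\ref{prop:operator} holds. Let $\mathcal U_n$ be the open set of $h\in C(\T^2;\R)$ for which the first $n$ eigenvalues of $H+h$ are simple. By analytic perturbation theory and $\cD\subset L^\infty$, the numbers $\lambda_m$ and $C_{mm'}$ with $m,m'\le n$ are real analytic on $\mathcal U_n$. The derivative of $\lambda_m$ in the direction $h'$ is $\int h'\phi_m^2$.

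\begin{lemma}\label{lem:connected}
The set $\mathcal U_n$ is connected. It contains a sequence along which $(C_{mm'})_{m,m'\le n}$ converges to a diagonal matrix with positive diagonal entries.
\end{lemma}

\begin{proof}
\textit{Step 1: connectedness.}
Let $h_0\neq h_1$ belong to $\mathcal U_n$. Consider real orthonormal pairs $(\phi,\psi)$ in an eigenspace of $H+h$ belonging to one of the first $n$ eigenvalues. We claim that there are a neighborhood of the segment $[h_0,h_1]$ and a finite-dimensional space $V\subset C(\T^2;\R)$, containing $h_1-h_0$, such that $\phi\psi\not\perp V$ for all such pairs with $h$ in that neighborhood. Otherwise, let $V$ increase to a dense subspace and let $h$ approach the segment. The pairs are bounded in $\cD$, so a subsequence converges uniformly to a pair of eigenfunctions with $\phi\psi=0$. This contradicts unique continuation.

Suppose that at a point of $h_0+V$ in this neighborhood one of the first $n$ eigenvalues has multiplicity $p\ge2$, with real orthonormal eigenfunctions $\psi_1,\dots,\psi_p$. Nearby, these $p$ eigenvalues are those of an analytic real symmetric matrix $\mathsf M$ with differential $h'\mapsto(\int h'\psi_\alpha\psi_{\alpha'})$. Every nontrivial combination of $\psi_1^2-\psi_2^2$ and $\psi_1\psi_2$ is a multiple of the product of a rotated pair. Hence $(\mathsf M_{11}-\mathsf M_{22},\mathsf M_{12})$ is a submersion, and the set where all $p$ eigenvalues coincide lies locally in a submanifold of codimension two.

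By the Lindel\"of property, the complement of $\mathcal U_n$ in $h_0+V$ is covered near the segment by countably many such submanifolds. Their projections along $h_1-h_0$ are null. Thus $\mathcal U_n$ contains arbitrarily small translates of the segment. Being open, it is connected.

\step{Step 2: separated wells.}
Choose $n$ disjoint closed discs. Restricting \eqref{eq:form} to $v\in\mathcal H^1_0$ of each disc defines $n$ Dirichlet operators. Each has a simple lowest eigenvalue: the form is unchanged under $v\mapsto|v|$, so Harnack's inequality shows that a ground state has no interior zero. Choose a continuous $h$, constant on each disc, so that the $n$ lowest eigenvalues become distinct and lie below all other eigenvalues of these operators.

Let $\zeta\ge0$ be continuous and vanish exactly on the discs. As $t\to\infty$, monotone convergence of forms and compactness show that the eigenvalues of $H+h+t\zeta$ converge to those of the direct sum. The first $n$ eigenfunctions are bounded in $e^X\mathcal H^1$. Up to sign, they converge in $L^4$ to the $n$ ground states, which have disjoint supports.
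\end{proof}

\subsection{Consequences for white noise}
Let $\mathcal T$ be a countable set of real trigonometric polynomials that is dense in $C(\T^2;\R)$. Shifting $\rho\xi$ by a trigonometric polynomial $h$ replaces $H$ by $H+h$. For a finite-dimensional space $V$ of such polynomials, Fubini's theorem shows that an event is null if it meets each slice $\xi+V$ in a Lebesgue null set. In particular, let $G$ be a measurable spectral functional that is continuous along lines where it is defined. Isolated zeros on a line are countable, so
\begin{equation}\label{eq:isolated}
 \PP\bigl(\text{for some $h\in\mathcal T$, $t=0$ is an isolated zero of }t\mapsto G(H+th)\bigr)=0 .
\end{equation}

\begin{theorem}[Simplicity, twist and joint densities]\label{thm:nondeg}
Almost surely all eigenvalues of $H$ are simple and $\mathcal A_J$ is invertible for every finite $J$. For every $n$, the law of $(\lambda_1,\dots,\lambda_n)$ is absolutely continuous.
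\end{theorem}

For the torus, the last assertion settles a point left open in \cite{BDM}, where the case of a single eigenvalue is proved.

\begin{proof}
Suppose that $\lambda_n=\dots=\lambda_{n+p-1}$ has multiplicity $p\ge2$, and take an orthonormal pair $\phi,\psi$ in its eigenspace. By unique continuation, $\int h\phi\psi\ne0$ for some $h\in\mathcal T$. The eigenvalue then splits at first order along $H+th$, so $t=0$ is an isolated zero of $\lambda_{n+p-1}-\lambda_n$. By \eqref{eq:isolated}, the spectrum is almost surely simple.

Now let $G$ be $\det\mathcal A_J$ with $J\subset\{1,\dots,n\}$, or $\det(C_{mm'})_{m,m'\le n}$. By Lemma~\ref{lem:connected}, $G$ is a nonzero analytic function on the connected set $\mathcal U_n\ni0$. Some homogeneous term of its Taylor series at $0$ is therefore nonzero at an element of $\mathcal T$. By \eqref{eq:isolated}, $G(H)\ne0$ almost surely.

In particular $\phi_1^2,\dots,\phi_n^2$ are almost surely linearly independent. Hence $h\mapsto(\lambda_1,\dots,\lambda_n)(H+h)$ is a local diffeomorphism at $0$ on the span of some $n$ elements of $\mathcal T$. Local diffeomorphisms pull null sets back to null sets, and there are countably many spans. Fubini's theorem gives absolute continuity.
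\end{proof}

Let $\Sigma=\{0\}\cup\{\pm\sqrt{\lambda_n}:\lambda_n>0\}$, and let $\se_1,\dots,\se_b$ be the standard basis of $\Z^b$. For a polynomial $P$, write $\norm P$ for the largest modulus of its coefficients.

\begin{proposition}[Diophantine properties]\label{prop:dioph}
Almost surely $0\notin\spec H$, and for each $J$ as in Theorem~\ref{thm:main} there are $\gamma,k_*>0$ such that $\mu=(\sqrt{\lambda_{n_i}})_{i\le b}$ satisfies
\begin{align}
 |\mu\cdot k+s-s'|&\ge(|k|+|s|+|s'|)^{-b-5},&& s,s'\in\Sigma,\ |k|\ge k_*,\label{eq:mel2}\\
 |\lambda_n-(\mu\cdot k)^2|&\ge\gamma\langle k\rangle^{-b-5},&&(k,n)\notin\{(\pm\se_i,n_i):i\le b\},\label{eq:mel1}\\
 |P(\mu)|&\ge2\gamma\norm P^{-\tau_0},&&0\ne P\in\Z[\omega_1,\dots,\omega_b],\ \deg P\le2.\label{eq:quad0}
\end{align}
Here $\tau_0$ depends only on $b$.
\end{proposition}

\begin{proof}
On a bounded set, a nonzero integer polynomial of degree at most two has $|\{|P|<t\}|\le Ct^{1/2}$. So \eqref{eq:quad0} holds for almost every vector if $\tau_0$ is large. It holds for $\mu$ by Theorem~\ref{thm:nondeg}, which also gives $0\notin\spec H$.

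For \eqref{eq:mel2}, work on a $b$-dimensional slice, in a small ball where $\mu$ is a coordinate system and $0$ is not an eigenvalue. Since $|\lambda_n(H+h)-\lambda_n(H+h')|\le\norm{h-h'}_\infty$, the elements of $\Sigma$ are Lipschitz functions of $\mu$ with a common constant. For large $|k|$, the function $\mu\cdot k+s-s'$ therefore has slope at least one in modulus along a coordinate direction. Each inequality in \eqref{eq:mel2} thus fails on a set of measure at most a constant times its right side. These measures are summable by \eqref{eq:weyl}. The Borel--Cantelli lemma and Fubini's theorem give \eqref{eq:mel2}.

Taking $s'=0$ gives \eqref{eq:mel1} for $|k|\ge k_*$. For the finitely many other $k$, it suffices that the left side does not vanish, and this follows from absolute continuity.
\end{proof}

We call $\omega\in\R^b$ \emph{Diophantine} if
\begin{equation}\label{eq:quad}
 |P(\omega)|\ge\gamma\norm P^{-\tau}\quad\text{for all nonzero integer polynomials $P$ with $\deg P\le2$.}
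\end{equation}
In a ball of radius $O(\eps)$ about $\mu$, only polynomials with $\norm P\ge c\eps^{-1/(\tau_0+1)}$ can violate \eqref{eq:quad} when $\tau\ge\tau_0$. Each does so on a set of measure $O(\norm P^{-\tau/2})$. We fix an integer $\tau=\tau(b)$ so large that the non-Diophantine points of such a ball have measure $O(\eps^{b+1})$.

\section{Resonant chains at high energy}

\subsection{A Wegner estimate at many energies}
Let $N$ be dyadic, $M=N^{200}$ and $B\le N$. We call the energies $E_1,\dots,E_r\in[N^2/100,N^2]$ \emph{$B$-separated} if they are pairwise more than $4B$ apart and, for each $i$, distinct points of $\Lambda(E_i,B)$ are more than $B$ apart. Given $a\in(0,1)$, let $\mathcal G_N$ be the event that parts (i) and (ii) of Proposition~\ref{prop:shell} hold at scale $N$ with $a/1000$ in place of $a$.

\begin{proposition}\label{prop:wegner}
Fix $a$ and $r$. If $N$ is large, $N^a\le B\le N$, and $E_1,\dots,E_r$ are $B$-separated, then
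\[
 \PP\bigl(\mathcal G_N\cap\{\dist(E_i,\spec H_M)\le2B^{-1/4}\text{ for all }i\}\bigr)\le B^{-r/12}.
\]
\end{proposition}

\begin{proof}
Order the energies increasingly. Put $\eta=B^{-1/4}$, $\pi_i=\pi_{E_i,B}$ and $\Lambda_i=\Lambda(E_i,B^{1/100})$. Let $\pi_i^0$ be the projection onto the thin shell $\Lambda_i$. The divisor bound gives $|\Lambda_i|\le B^{1/90}$.

\step{Step 1: triangular comparison operators.}
Define
\[
 R_i=\rho\sum_{i'\ge i}\sum_{j\in\Lambda_{i'}}g_{2j}e_{2j}
     -\rho\sum_{j\in\Lambda_i}g_{2j}\,|e_j\rangle\langle e_{-j}|,
 \qquad H^{(i)}=H_M-R_i ,
\]
where the first sum acts by multiplication. The operator $H^{(i)}$ is self-adjoint and commutes with complex conjugation. It does not depend on $g_{2j}$ for $j\in\Lambda_{i'}$, $i'>i$. For $j\in\Lambda_i$, it depends on $g_{2j}$ only through the matrix entries $(j,-j)$ and $(-j,j)$.

We claim that
\begin{equation}\label{eq:R0}
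 \pi_iR_i\pi_i=0 .
\end{equation}
Let $j',j''\in\Lambda(E_i,B)$ and $j'-j''=2j$, with $j\in\Lambda_{i'}$ and $i'\ge i$. The parallelogram law gives
\[
 |j'+j''|^2=2|j'|^2+2|j''|^2-4|j|^2\le4(E_i-E_{i'})+8B .
\]
This is impossible for $i'>i$. For $i'=i$, the points $j'$ and $-j''$ of $\Lambda(E_i,B)$ are at most $\sqrt{8B}\le B$ apart, so they coincide. Then $(j',j'')=(j,-j)$, and this entry of $R_i$ is zero. This proves \eqref{eq:R0}.

\step{Step 2: a resonance produces a large resolvent entry.}
On $\mathcal G_N$ we have $\norm{R_i}\le B^{1/80}$. Let $\phi$ be a normalized eigenfunction of $H_M$ with eigenvalue within $2\eta$ of $E_i$. Let $\chi$ be the spectral projection of $H^{(i)}$ onto $[E_i-B^{1/40},E_i+B^{1/40}]$, and put $\psi=\chi\phi$. Then $\norm{\phi-\psi}\le2B^{-1/80}$. Proposition~\ref{prop:shell}(ii) gives $\norm{(1-\pi_i^0)\phi}\le2B^{1/1000-1/200}$. Hence $\norm{\pi_i^0\psi}\ge1/2$.

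Every unit vector $\psi'$ in the range of $\chi$ satisfies $\norm{(H_M-E_i)\psi'}\le2B^{1/40}$. By \eqref{eq:R0} and Proposition~\ref{prop:shell}(ii),
\[
 |\langle\psi',R_i\phi\rangle|
 \le\norm{R_i}\bigl(\norm{(1-\pi_i)\psi'}+\norm{(1-\pi_i)\phi}\bigr)
 \le CB^{\frac1{80}+\frac1{1000}+\frac1{40}-\frac12}\le\eta .
\]
Thus $\norm{(H^{(i)}-E_i)\psi}\le3\eta$. For $G=(H^{(i)}-E_i-\sqrt{-1}\,\eta)^{-1}$ we obtain
\[
 (8\eta)^{-2}\le\norm{\pi_i^0G}^2\le\operatorname{tr}(\pi_i^0GG^*\pi_i^0)
 =\eta^{-1}\sum_{j\in\Lambda_i}\operatorname{Im}G_{jj}.
\]
Consequently the event $\mathcal F_i=\{\max_{j\in\Lambda_i}|G_{jj}|\ge B^{1/5}\}$ occurs.

\step{Step 3: averaging over one Fourier coefficient.}
The perturbation by $g_{2j}$ has no sign. As for the non-monotone models of \cite{ESS}, we use an estimate for polynomials. Fix $j\in\Lambda_i$ and condition on all variables except $z=\rho g_{2j}$. By the Schur complement formula, the compression of $G$ to the span of $e_j,e_{-j}$ is the inverse of
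\[
 \begin{pmatrix}\alpha_0&\alpha_1+z\\ \alpha_2+\bar z&\alpha_0\end{pmatrix},
\]
where $\alpha_0,\alpha_1,\alpha_2$ do not depend on $z$. The diagonal entries agree because $H^{(i)}$ is real, which gives $G_{jj}=G_{-j,-j}$. Thus $G_{jj}=\alpha_0/p(z)$, where $p(z)=\alpha_0^2-(\alpha_1+z)(\alpha_2+\bar z)$. By orthogonality,
\[
 \Xi^2:=\EE_z|p|^2=|\alpha_0^2-\alpha_1\alpha_2-\rho^2|^2+\rho^2(|\alpha_1|^2+|\alpha_2|^2)+\rho^4 .
\]
It follows that $|\alpha_0|^2\le\Xi+\Xi^2/(2\rho^2)+\rho^2\le3\Xi^2/\rho^2$.

The Carbery--Wright inequality \cite{CaW} states that a nonzero polynomial $p$ of degree at most two in Gaussian variables satisfies $\PP(|p|\le t\norm p_{L^2})\le Ct^{1/2}$. Hence $\PP_z(|G_{jj}|\ge B^{1/5})\le C_\rho B^{-1/10}$. Summing over $j\in\Lambda_i$ gives
\[
 \PP\bigl(\mathcal F_i\bigm|g_m,\ m\notin2\Lambda_i\bigr)\le C_\rho B^{1/90-1/10}\le B^{-1/12}.
\]
By Step~1, the events $\mathcal F_1,\dots,\mathcal F_{i-1}$ are measurable with respect to this conditioning. Applying the estimate for $i=r,r-1,\dots,1$ gives $\PP(\bigcap_i\mathcal F_i)\le B^{-r/12}$.
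\end{proof}

\begin{corollary}[Absence of resonant chains]\label{cor:chains}
Given $b$ and $a$, there is $r$ with the following property. Almost surely, for all large dyadic $N$ and all integers $B\in[N^a,N]$, there are no $(\sigma,w,\omega)\in[-N,N]^{b+2}$ and $k_1=0,k_2,\dots,k_r\in\Z^b$ such that
\begin{enumerate}[label=\textup{(\alph*)}]
\item $|k_{i+1}-k_i|\le B^{1/(25b)}$ for all $i<r$;
\item the energies $E_i=(\sigma+\omega\cdot k_i)^2-w$ are $B$-separated;
\item $\dist(E_i,\spec H)\le B^{-1/4}$ for all $i$.
\end{enumerate}
\end{corollary}

\begin{proof}
At most $B^{r/24}$ sequences satisfy (a). Divide $[-N,N]^{b+2}$ into cubes of side $N^{-5}$. On each cube the $E_i$ vary by $O(N^{-2})$. For each sequence and each cube, choose a point satisfying (b), if there is one. This choice is deterministic. Almost surely, for large $N$, a configuration satisfying (a)--(c) forces the event of Proposition~\ref{prop:wegner} at a chosen point, by Proposition~\ref{prop:shell}. The union of these events has probability at most $CN^{6b+13-ar/24}$, which is summable if $r$ is large.
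\end{proof}

\subsection{Linked sites}
Fix $\sigma\in\R$, $|w|\le1$, and a Diophantine $\omega$ with $|\omega-\mu|\le1$. Put $E_k=(\sigma+\omega\cdot k)^2-w$. We call the site $k$ \emph{linked} if there are $(l,m)\in(\Z^b\times\Z^2)\setminus\{0\}$, with $|l|,|m|\le B$, and a point $j$ such that
\begin{equation}\label{eq:link}
 j\in\Lambda(E_k,B),\qquad j+m\in\Lambda(E_{k+l},B).
\end{equation}

\begin{lemma}\label{lem:links}
Put $A_0=4\tau+6$. If $B$ is large, $q\ge B^{\tau+3}$ and $|\sigma|\ge q^{A_0}$, then at most $B^{b+3\tau+7}$ sites of $Q_q$ are linked.
\end{lemma}

\begin{proof}
We may assume $\sigma>0$. Write $\hat\jmath=j/|j|$. For $k\in Q_{2q}$, every $j\in\Lambda(E_k,B)$ has $|j|=\sigma+\omega\cdot k+O(B/\sigma)$. Hence \eqref{eq:link}, for any $k,k+l\in Q_{2q}$ and $|m|\le Cq$, implies
\begin{equation}\label{eq:cone}
 \hat\jmath\cdot m=\omega\cdot l+O\bigl((B+|m|^2)/\sigma\bigr).
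\end{equation}

\step{Step 1: a link determines the direction of $j$.}
For a link we have $m\neq0$, by \eqref{eq:cone} and \eqref{eq:quad}. The number $\Delta_0=|m|^2-(\omega\cdot l)^2$ satisfies $|\Delta_0|\ge cB^{-2\tau}$ by \eqref{eq:quad}, and $(\hat\jmath\wedge m)^2=\Delta_0+O(B^3/\sigma)$. So $\Delta_0>0$ and
\begin{equation}\label{eq:wedge}
 \hat\jmath\wedge m=\pm\sqrt{\Delta_0}+O(B^{\tau+3}/\sigma).
\end{equation}
Call $(l,m,\pm)$ the type of the link. There are $O(B^{b+2})$ types.

Let $k,k'\in Q_q$ have links of the same type, with points $j,j'$. Put $l'=k'-k$ and $m'=j'-j$. By \eqref{eq:cone} and \eqref{eq:wedge}, $|\hat\jmath-\hat\jmath'|\le CB^{\tau+3}/\sigma$. Hence $|m'|\le Cq$, and \eqref{eq:cone} also applies to $(l',m')$.

\step{Step 2: links of one type lie on a short segment.}
Since $\hat\jmath$ is a unit vector, $|(\hat\jmath\cdot m')m-(\hat\jmath\cdot m)m'|=|m\wedge m'|$. The integer polynomial
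\[
 P(\omega)=|(\omega\cdot l')m-(\omega\cdot l)m'|^2-(m\wedge m')^2
\]
therefore takes a value $O(q^5/\sigma)$ at our frequency, while $\norm P\le Cq^4$. By \eqref{eq:quad} it is the zero polynomial. Its constant term gives $m'=tm$ for some $t\in\R$, and its quadratic part then gives $l'=tl$.

If $l=0$, then $k'=k$. Otherwise we use $j'\wedge m=j\wedge m$. With \eqref{eq:wedge} this gives $\bigl||j'|-|j|\bigr|\sqrt{\Delta_0}\le CB^{\tau+3}$. Thus $|t|\,|\omega\cdot l|\le CB^{2\tau+3}$, and \eqref{eq:quad} yields $|l'|\le CB^{3\tau+4}$. As $l'$ lies on a fixed line, each type occurs at $O(B^{3\tau+4})$ sites.
\end{proof}

\section{Multiscale analysis of the linearized operator}

\subsection{Notation and choice of constants}
Let $\Omega_*$ be the event on which the almost-sure conclusions of Sections 2--4 hold, for all $b$, all $J$ and all rational $a$. From now on a realization in $\Omega_*$, the set $J$ and the function $f$ are fixed. Constants may depend on them, and $\eps$ is sufficiently small. Put
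\[
 \beta=\frac1{800b(b+3\tau+9)},\quad C_0=3b+6,\quad \vartheta=\frac\beta{20C_0},\quad
 A=\frac{4A_0}\vartheta,\quad \delta=\frac{\vartheta}{100A(b+8)},
\]
\[
 q_0=\lceil\eps^{-\delta}\rceil,\qquad q_1=q_0^{3/\vartheta},\qquad K_0=q_0^A,\qquad
 L_q=e^{q^{\beta/4}},\qquad\eta_q=e^{-q^{\beta/2}} .
\]
Then $A>1000/\beta$ and $q_1^{A(b+8)}\le\eps^{-1/20}$. The scale $q$ is always an integer with $q\ge q_0$, and so it is large.

For an even sequence $W=(W_k)_{k\in\Z^b}$ of functions on $\T^2$, let
\[
 \norm W_*=\sum_ke^{2|k|^{1/8}}\norm{W_k}_{C^{1/2}} .
\]
The pair $(\omega,W)$ is \emph{admissible} if $|\omega-\mu|\le C_*\eps$ and $\norm W_*\le C_*\eps$. The constant $C_*$ is fixed in Section~6. Unless we say otherwise, $\omega$, $W$ and $\sigma$ are real. Define
\[
 (\cL(\sigma)v)_k=\bigl(H-(\sigma+\omega\cdot k)^2\bigr)v_k+\sum_lW_{k-l}v_l .
\]
We write $\norm v_\infty=\sup_k\norm{v_k}$, and $\norm v$ for the norm in $\ell^2(\Z^b;L^2)$.

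A site $k$ is \emph{$(R,\Gamma)$-regular at $\sigma$} if
\begin{equation}\label{eq:regular}
 \norm{v_k}\le\Gamma\max_{|l-k|\le R}\norm{(\cL(\sigma)v)_l}+\tfrac12\norm v_\infty
\end{equation}
for every bounded sequence $v$ with $v_l\in\cD$ for $|l-k|\le R$. This is equivalent to regularity of the site $0$ at $\sigma+\omega\cdot k$. For example,
\begin{equation}\label{eq:trivial}
 \dist\bigl((\sigma+\omega\cdot k)^2,\spec H\bigr)\ge t\ge\eps^{1/2}
 \quad\Longrightarrow\quad k\text{ is $(0,1/t)$-regular}.
\end{equation}
If this distance is less than a small number $t$, then $\dist(\sigma+\omega\cdot k,\Sigma)\le Ct$, because $0\notin\spec H$.

Finally, put
\[
 s_q(\sigma)=\inf\{\norm{\cL(\sigma)v}:\ v\in\ell^2(Q_q;\cD),\ \norm v=1\},
 \qquad \cR_q=\{\sigma\in\R:s_q(\sigma)<e^{-q^\beta}\}.
\]
Here $\cL(\sigma)v$ is measured on all of $\Z^b$. Since $W$ is even, $\cR_q=-\cR_q$.

\subsection{Decay and coupling lemmas}

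\begin{lemma}[Decay]\label{lem:decay}
Let $d$ be large, $\Gamma\geq1$ and $R+(\log\Gamma)^8\le\sqrt d$. If all sites of $k_0+Q_d$ are $(R,\Gamma)$-regular, then
\[
 \norm{v_{k_0}}\le4\Gamma\Phi+e^{-d^{1/8}}\norm v_\infty,\qquad
 \Phi=\max_{|l-k_0|\le d+R}\norm{(\cL v)_l}.
\]
This remains true for complex admissible pairs, and with $2/3$ in place of $1/2$ in \eqref{eq:regular}.
\end{lemma}

\begin{proof}
Put $\varphi(k)=d^{-7/8}\min(|k-k_0|,d)$ and $m=\sup_ke^{-\varphi(k)}\norm{v_k}$. Note that $|\varphi(k)-\varphi(l)|\le|k-l|^{1/8}$. For $|k-k_0|\le d$, apply \eqref{eq:regular} to the restriction of $v$ to $k+Q_{3\sqrt d}$. On this cube $\varphi$ varies by $O(d^{-3/8})$. For $|l-k|\le R$, the restriction changes $(\cL v)_l$ by at most
\[
 me^{\varphi(l)}\sum_{|n|\ge2\sqrt d}\norm{W_n}_{L^\infty}e^{|n|^{1/8}}\le C\eps\,me^{\varphi(l)}/\Gamma .
\]
Hence $e^{-\varphi(k)}\norm{v_k}\le\Gamma\Phi+\frac34m$. For $|k-k_0|>d$ the left side is at most $e^{-d^{1/8}}\norm v_\infty$. Taking the supremum over $k$ proves the lemma.
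\end{proof}

A site is \emph{$q$-good} if it is $(q^\beta,e^{q^{\beta/2}})$-regular. A \emph{$q$-chain} is a sequence of distinct sites of $Q_q$ that are not $q$-good, with steps of length at most $\ell=q^{16\beta}$.

\begin{lemma}[Coupling]\label{lem:coupling}
Suppose that $\sigma\notin\cR_q$ and that every $q$-chain at $\sigma$ has at most $q^{3/4}$ sites. Then the site $0$ is $(q,e^{2q^\beta})$-regular at $\sigma$.
\end{lemma}

\begin{proof}
Let $\mathcal C$ consist of $0$ and the sites of all chains that start within $\ell$ of $0$. Then $\mathcal C\subset Q_{q/2}$, and every site with $0<\dist(k,\mathcal C)\le\ell$ is $q$-good. Put $\Phi=\max_{l\in Q_q}\norm{(\cL v)_l}$. Lemma~\ref{lem:decay} with $d=\ell/5$ gives
\[
 \norm{v_l}\le\Phi':=4e^{q^{\beta/2}}\Phi+e^{-q^{2\beta}/2}\norm v_\infty
 \qquad\text{if }\ \ell/4\le\dist(l,\mathcal C)\le3\ell/4 .
\]
Let $\mathcal V=\{k:\dist(k,\mathcal C)\le\ell/2\}$. The difference $\cL(1_{\mathcal V}v)-1_{\mathcal V}\cL v$ consists of terms $\pm W_{k-l}v_l$ with exactly one of $k,l$ in $\mathcal V$. If $|k-l|\le\ell/4$, the preceding bound applies to $v_l$. Otherwise $e^{-2|k-l|^{1/8}}\norm{v_l}\le\Phi'$. The difference therefore has norm at most $|Q_q|\Phi'$, and
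\[
 \norm{v_0}\le\norm{1_{\mathcal V}v}\le e^{q^\beta}|Q_q|(\Phi+\Phi')\le e^{2q^\beta}\Phi+\tfrac12\norm v_\infty .\qedhere
\]
\end{proof}

The next lemma starts the induction. Its second part is where Section~4 is used.

\begin{lemma}[Initial scales]\label{lem:initial}
Let $(\omega,W)$ be admissible, $\omega$ Diophantine, and $|\sigma|\le q^A$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $q\le q_1$, all but $(2k_*+1)^b$ sites of $Q_q$ are $(0,\eps^{-1/10})$-regular.
\item If $|\sigma|\ge q^{A_0}$, every $q$-chain has at most $q^{3/4}$ sites.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), suppose that $k,k'\in Q_q$ are both exceptional. By \eqref{eq:trivial}, $|\mu\cdot(k-k')+s-s'|\le C\eps^{1/10}$ for some $s,s'\in\Sigma$ of size $O(q^A)$. Then \eqref{eq:mel2} forces $|k-k'|<k_*$.

For (ii), let $N\in[2|\sigma|,4|\sigma|)$ be dyadic and put $B=\lceil q^{400b\beta}\rceil$. Then $N^{\beta/A}\le B\le N$ and $\ell\le B^{1/(25b)}$. Let $w$ be the mean of $W_0$, and let $W'$ be $W$ with $W_0$ replaced by $W_0-w$. With $E_k=(\sigma+\omega\cdot k)^2-w$ we have
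\begin{equation}\label{eq:shifted}
 (H-E_k)v_k=(\cL v)_k-\sum_lW'_{k-l}v_l .
\end{equation}

\step{Step 1: unlinked nonresonant sites are good.}
Suppose that $k\in Q_q$ is not linked and that $\dist(E_k,\spec H)>B^{-1/4}$. Put $\pi_l=\pi_{E_l,B}$, $\chi=\chi_{E_k}$ and $\Phi=\max_{|l-k|\le q^\beta}\norm{(\cL v)_l}$. For $|l-k|\le q^\beta$, Proposition~\ref{prop:shell}(ii) and \eqref{eq:shifted} give
\[
 \norm{(1-\pi_l)v_l}\le B^{-2/5}(\Phi+2\norm v_\infty),\qquad \norm{\chi(1-\pi_k)}\le2B^{-2/5}.
\]
The function $W'_{k-l}$ is uniformly within $CB^{-1/2}\norm{W'_{k-l}}_{C^{1/2}}$ of a trigonometric polynomial with the same mean and with frequencies $|m|\le B$. Since $k$ is not linked and $W_0'$ has mean zero, this polynomial has no matrix entry between the two shells. So
\[
 \norm{\pi_kW'_{k-l}\pi_l}\le CB^{-1/2}\norm{W'_{k-l}}_{C^{1/2}} .
\]
The terms of \eqref{eq:shifted} with $|l-k|>q^\beta$ contribute at most $B^{-1}\norm v_\infty$. Applying $\chi$ and $1-\chi$ to \eqref{eq:shifted}, we find
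\[
 \norm{\chi v_k}\le B^{1/4}\bigl(2\Phi+B^{-2/5}\norm v_\infty\bigr),\qquad
 \norm{(1-\chi)v_k}\le\Phi+C\eps\norm v_\infty .
\]
Thus $k$ is $(q^\beta,B)$-regular, and hence $q$-good.

\step{Step 2: the length of a chain.}
Let $r$ be given by Corollary~\ref{cor:chains} with $a=\beta/A$. Suppose that a chain contains $r$ consecutive unlinked sites. By \eqref{eq:quad} their energies differ by at least $cNq^{-\tau}>4B$. The absence of links with $l=0$ then shows that these energies are $B$-separated. By Step~1 each is within $B^{-1/4}$ of $\spec H$. After translating the first site to the origin, this contradicts the corollary. By Lemma~\ref{lem:links}, a chain therefore has at most $r(B^{b+3\tau+7}+1)\le q^{3/4}$ sites.
\end{proof}

\subsection{The resonant shifts}
Fix $\Theta\ge2$ such that $|\omega\cdot k|\le\Theta|k|/2$ whenever $|\omega-\mu|\le1$. For $|\sigma|\ge\Theta q$ the operator is monotone in $\sigma$ on $Q_q$. For smaller $\sigma$ we use analyticity instead.

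\begin{lemma}[Large shifts]\label{lem:high}
There are functions $z_i(\omega,W)$ of the admissible pair, $1\le i\le L_q^3$, with
\[
 |z_i(\omega,W)-z_i(\omega',W')|\le C\bigl(q|\omega-\omega'|+\norm{W-W'}_*\bigr),
\]
such that every $\sigma\in\cR_q$ with $\Theta q\le|\sigma|\le L_q$ is within $e^{-q^\beta}$ of some $\pm z_i$.
\end{lemma}

\begin{proof}
Let $t_1\le t_2\le\cdots$ be the eigenvalues of the compression of $\cL(\sigma)$ to $Q_q$. For $\sigma\ge\Theta q$, the $\sigma$-derivative of this operator is at most $-\sigma$, and its $\omega$-derivative has norm $O(q\sigma)$. By min--max, each $t_i$ decreases in $\sigma$ at rate at least one, and $z_i=\min\{\sigma\ge\Theta q:t_i(\sigma)\le0\}$ has the stated Lipschitz bound. If $\sigma\in\cR_q\cap[\Theta q,L_q]$, then $|t_i(\sigma)|<e^{-q^\beta}$ for some $i$, and $i\le C|Q_q|L_q^2\le L_q^3$ by \eqref{eq:weyl}. Hence $|\sigma-z_i|\le e^{-q^\beta}$. Negative shifts follow by symmetry.
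\end{proof}

For $|\sigma|\le20\Theta q$ we reduce $s_q$ to a finite matrix. Split $v\in\ell^2(Q_q;\cD)$ as $x+y$, according to whether $H\le q^3$ or $H>q^3$. The space of the $x$'s has dimension $D\le q^{b+4}$. Put $\sL_0x=\cL x$ and $\sL_1y=\cL H^{-1}y$. The operator $\sL_1$ differs from the isometric inclusion by $O(1/q)$. With $\tp$ denoting the complex linear transpose, define
\[
 S=\sL_0\tp\bigl(1-\sL_1(\sL_1\tp\sL_1)^{-1}\sL_1\tp\bigr)\sL_0 .
\]
This matrix is holomorphic, with $\norm S\le q^7$, on the complex domain $|\sigma|\le20\Theta q$, $|\omega-\mu|\le1$, $\norm W_*\le1$. For real arguments it is real symmetric and
\begin{equation}\label{eq:Smin}
 \langle Sx,x\rangle=\min_y\norm{\cL(x+y)}^2 .
\end{equation}
If $\norm v=1$ and $\norm{\cL v}\le1$, then $\norm y\le Cq^{-3}$. The least eigenvalue of $S$ therefore satisfies
\begin{equation}\label{eq:Scompare}
 s_q^2\le\lambda_{\min}(S),\qquad\text{and}\qquad \lambda_{\min}(S)\le4s_q^2\quad\text{if }s_q<1 .
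\end{equation}

We use Cartan's estimate in the following form \cite[Lecture~11]{Levin}. Let $\sigma_0\in\R$, and let $g$ be holomorphic with $|g|\le e$ in the disc $|\sigma-\sigma_0|\le20\varrho$. Suppose that $|g(\sigma_1)|\ge e^{-m}$ for some $|\sigma_1-\sigma_0|\le\varrho$, where $m\ge1$. Then, with absolute constants,
\begin{equation}\label{eq:cartan}
 \bigl|\{\sigma\in[\sigma_0-\varrho,\sigma_0+\varrho]:|g(\sigma)|\le e^{-t}\}\bigr|\le C\varrho\,e^{-ct/m},\qquad t>0.
\end{equation}

\begin{lemma}[Small shifts]\label{lem:cartan}
Let $q^{3b+16}\le\Gamma\le e^{q^{\beta/10}}$. Suppose that for every $\sigma_0\in[-2\Theta q,2\Theta q]$:
\begin{enumerate}[label=\textup{(\alph*)}]
\item all but $q^{\beta/10}$ sites of $Q_q$ are $(q,\Gamma)$-regular at $\sigma_0$;
\item all sites of $Q_q$ are $(q,e^{q^{\beta/10}})$-regular at some real $\sigma_1$ with $|\sigma_1-\sigma_0|\le\Gamma^{-3}$.
\end{enumerate}
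Then
\begin{equation}\label{eq:LDT}
 \bigl|\{\sigma\in[-2\Theta q,2\Theta q]:s_q(\sigma)^2<e^{-q^\beta}\}\bigr|<\eta_q .
\end{equation}
\end{lemma}

\begin{proof}
\textit{Step 1: the number of small eigenvalues.}
Let $v\in\ell^2(Q_q;\cD)$ satisfy $\chi_{(\sigma_0+\omega\cdot k)^2}v_k=0$ at the exceptional sites of (a). These are at most $q^{\beta/5}$ linear conditions by Proposition~\ref{prop:shell}(iv), and they involve only the component $x$. For such $v$, inequality \eqref{eq:regular} holds at the exceptional sites too. So $\norm v_\infty\le2\Gamma\norm{\cL(\sigma_0)v}$. By \eqref{eq:Smin}, at most $q^{\beta/5}$ eigenvalues of $S(\sigma_0)$ are below $t_0=(4|Q_q|\Gamma^2)^{-1}$. In the same way, (b) gives $\lambda_{\min}(S(\sigma_1))\ge(4|Q_q|)^{-1}e^{-2q^{\beta/10}}$.

\step{Step 2: a normalized determinant.}
Put
\[
 \widehat S(\sigma)=(S(\sigma_0)+t_0/D)^{-1/2}\,S(\sigma)\,(S(\sigma_0)+t_0/D)^{-1/2},\qquad g=\det\widehat S .
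\]
For complex $\sigma$ with $|\sigma-\sigma_0|\le20\Gamma^{-3}$ we have $\norm{S(\sigma)-S(\sigma_0)}\le Cq^7\Gamma^{-3}\le t_0/D^2$. Thus $\norm{\widehat S(\sigma)-\widehat S(\sigma_0)}\le1/D$ and $|g|\le e$.

At $\sigma_1$, all but $q^{\beta/5}$ eigenvalues of $\widehat S$ are at least $1-2/D$, and the others are at least $e^{-3q^{\beta/10}}$. Hence $g(\sigma_1)\ge\exp(-4q^{3\beta/10})$. At a real point of the disc with $s_q^2<e^{-q^\beta}$, \eqref{eq:Scompare} gives $|g|\le4eDt_0^{-1}e^{-q^\beta}\le e^{-q^\beta/2}$. By \eqref{eq:cartan}, such points occupy a proportion at most $C\exp(-cq^{7\beta/10})$ of the interval $|\sigma-\sigma_0|\le\Gamma^{-3}$. Covering $[-2\Theta q,2\Theta q]$ by these intervals proves \eqref{eq:LDT}.
\end{proof}

\begin{lemma}[Algebraic description]\label{lem:roots}
Assume \eqref{eq:LDT}. Let $\widetilde S(\sigma)$ be a real symmetric matrix polynomial with $\norm{\widetilde S-S}\le e^{-q/2}$ on $[-2\Theta q,2\Theta q]$. Then $\det(\widetilde S-e^{-3q^\beta/2})$ is not identically zero, and every point of $\cR_q\cap[-\Theta q,\Theta q]$ is within $\eta_q$ of one of its real zeros.
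\end{lemma}

\begin{proof}
By \eqref{eq:Scompare}, $\lambda_{\min}(\widetilde S)$ is less than $e^{-3q^\beta/2}$ on $\cR_q$, and greater than $e^{-3q^\beta/2}$ outside the set in \eqref{eq:LDT}. That set contains no interval of length $\eta_q$. The intermediate value theorem completes the proof.
\end{proof}

\subsection{Induction on scales}
The only further hypothesis is the absence of distant double resonances at large shifts:
\begin{equation}\label{eq:H}
 \sigma,\ \sigma+\omega\cdot k\in\cR_q\cap\{\Theta q\le|\cdot|\le L_q\},\quad |k|\le L_q
 \quad\Longrightarrow\quad|k|\le q^2 .
\end{equation}

\begin{proposition}\label{prop:MSA}
Let $(\omega,W)$ be admissible and $\omega$ Diophantine. Suppose that \eqref{eq:H} holds for $q_0\le q\le\bar q$. Then, for each such $q$:
\begin{enumerate}[label=\textup{(\Roman*)}]
\item if $|\sigma|\le q^A$ and $\sigma\notin\cR_q$, the site $0$ is $(q,e^{2q^\beta})$-regular at $\sigma$;
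\item the estimate \eqref{eq:LDT} holds;
\item if $|\sigma|\le L_q/2$, then $\sigma+\omega\cdot k\in\cR_q$ for at most $q^{C_0}$ sites with $|k|\le L_q/\Theta$.
\end{enumerate}
\end{proposition}

\begin{proof}
\textit{Step 1: (II) implies (III).}
Apply Lemma~\ref{lem:roots} to the Taylor polynomial of $S$ of degree $q$ at $\sigma=0$. It shows that $\cR_q\cap[-\Theta q,\Theta q]$ is covered by $q^{b+5}$ intervals of length $2\eta_q$. Since $2\eta_q<\gamma L_q^{-\tau}$, each contains at most one of the points $\sigma+\omega\cdot k$. By \eqref{eq:H}, at most $(2q^2+1)^b$ further points lie in $\cR_q$.

\step{Step 2: the scales $q\le q_1$.}
Assertion (I) follows from Lemmas \ref{lem:initial}(i) and \ref{lem:coupling}. For (II), apply Lemma~\ref{lem:cartan} with $\Gamma=\eps^{-1/10}$. Condition (a) is Lemma~\ref{lem:initial}(i). By \eqref{eq:trivial}, all sites of $Q_q$ are $(0,\eps^{-1/2})$-regular at every $|\sigma|\le3\Theta q$ outside a set of measure $Cq^{b+2}\eps^{1/2}<\Gamma^{-3}$. This gives (b).

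\step{Step 3: the scales $q>q_1$.}
Assume (I)--(III) at all smaller scales. Put $p=\lceil q^{\vartheta/3}\rceil$ and $p'=\lceil q^\vartheta\rceil$. Then $q_0\le p\le p'<q$ and $p^A\ge2q^{A_0}$.

Let $|\sigma|\le q^{A_0}$. By (I) and (III) at scale $p$, all but $p^{C_0}\le q^{\beta/10}$ sites of $Q_q$ are $(p,e^{2p^\beta})$-regular, and hence $q$-good. For $q^{A_0}\le|\sigma|\le q^A$, Lemma~\ref{lem:initial}(ii) bounds the chains. In both cases Lemma~\ref{lem:coupling} gives (I).

For (II), apply Lemma~\ref{lem:cartan} with $\Gamma=e^{2p^\beta}$. Condition (a) has just been verified. By (II) at scale $p'$ and Lemma~\ref{lem:high}, the set $\cR_{p'}\cap[-L_{p'},L_{p'}]$ has measure at most $2\eta_{p'}$. Since $2|Q_q|\eta_{p'}<\Gamma^{-3}$, there is $\sigma_1$ within $\Gamma^{-3}$ of $\sigma_0$ such that $\sigma_1+\omega\cdot k\notin\cR_{p'}$ for all $k\in Q_q$. Now (I) at scale $p'$ gives (b).
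\end{proof}

\subsection{Exclusion of frequencies}
For $|k|>K_0$, let $q(k)$ be the least integer $q\ge q_0$ such that
\[
 |k|\le e^{q^{\beta/5}},\qquad|\omega\cdot k|\le q^A .
\]
Then $q(k)\le|k|^{2/A}$. We shall arrange that $\omega\cdot k\notin\cR_{q(k)}$. We use an elementary planar form of Bourgain's elimination lemma \cite[Chapter~9]{B05}.

\begin{lemma}[Steep lines]\label{lem:steep}
Let $P(t,\sigma)$ be a real polynomial of degree at most $d$, let $Z$ be an interval, and let $\varphi_1,\dots,\varphi_n$ be affine functions with slopes of modulus at least $K$. Consider the set of $t$ for which $P(t,\cdot)$ is not identically zero and has a zero in $Z$ within $\eta$ of some $\varphi_i(t)$. Its measure is at most $Cd^3(|Z|+n\eta)/K$.
\end{lemma}

\begin{proof}
Remove repeated factors of $P$ and factors depending on $t$ alone. By B\'ezout's theorem, the real zero set then consists of finitely many points and $O(d^3)$ graphs of analytic functions $\sigma(t)$ on open intervals, on each of which either $|\sigma'|\ge K/2$ throughout or $|\sigma'|\le K/2$ throughout. In the first case, $\sigma(t)\in Z$ on a set of measure at most $2|Z|/K$. In the second case, $|\sigma-\varphi_i|\le\eta$ on a set of measure at most $4\eta/K$.
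\end{proof}

Let $\cO=\omega(\Pi_\eps)$. Since $\mathcal A_J$ is invertible, $I\mapsto\omega(I)$ is bi-Lipschitz uniformly in $\eps$, and $|\cO|\asymp\eps^b$.

\begin{proposition}\label{prop:exclusion}
Let $\cO'\subset\cO$ and $e^{-q^{\beta/10}}\le h\le\eps$, with $h\ge c\eps$ if $q=q_0$. Let $W^{[q]}(\omega)$ be holomorphic on the complex $h$-neighborhood of $\cO'$ and real for real $\omega$. Assume that $(\omega,W^{[q]}(\omega))$ is admissible and $\norm{\partial_\omega W^{[q]}}_*\le C$ there.

Then there is a Borel set $\mathcal E_q$, with $|\mathcal E_q|\le q^{-2}\eps^b$, such that the following holds for every admissible pair $(\omega,W)$ with $\omega\in\cO'\setminus\mathcal E_q$ and $\norm{W-W^{[q]}(\omega)}_*\le e^{-q}$. Condition \eqref{eq:H} holds at scale $q$. If \eqref{eq:LDT} also holds at this scale, then $\omega\cdot k\notin\cR_q$ whenever $|k|>K_0$ and $q(k)=q$.
\end{proposition}

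\begin{proof}
Cover $\cO'$ by the grid cubes of side $h/10$ that meet it. Their total volume is $O(\eps^b)$. It suffices to remove a proportion $O(q^{-3})$ of each cube.

\step{Step 1: large shifts.}
Let $z,z'$ range over $0$ and the functions $\pm z_i(\omega,W^{[q]}(\omega))$ of Lemma~\ref{lem:high}. They are $Cq$-Lipschitz on the cube. Remove the sets
\[
 |\omega\cdot k+z-z'|\le4e^{-q^\beta},\qquad q^2\le|k|\le L_q .
\]
Along a largest coordinate of $k$, the function $\omega\cdot k+z-z'$ has slope of modulus at least $|k|/2$. The proportion removed is thus at most $CL_q^{b+6}e^{-q^\beta}/h\le q^{-3}$. For the remaining $\omega$, Lemma~\ref{lem:high} gives \eqref{eq:H}. It also gives $\omega\cdot k\notin\cR_q$ when $q(k)=q$ and $|\omega\cdot k|\ge\Theta q$.

\step{Step 2: small shifts.}
Let $q(k)=q$ and $|\omega\cdot k|<\Theta q$. By minimality of $q(k)$ we have $K\le|k|\le L_q$, where
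\[
 K=K_0\quad\text{if }q=q_0,\qquad K=e^{(q-1)^{\beta/5}}\quad\text{if }q>q_0 .
\]
Let $\widetilde S(\omega,\sigma)$ be the Taylor polynomial of total degree $q$ of $S(\omega,W^{[q]}(\omega),\sigma)$, at the center of the cube and $\sigma=0$. For $\omega$ in the cube and $|\sigma|\le2\Theta q$, Cauchy's estimates give
\[
 \norm{\widetilde S(\omega,\sigma)-S(\omega,W,\sigma)}\le Cq^7(10^{-q}+e^{-q})\le e^{-q/2}.
\]
The polynomial $P=\det(\widetilde S-e^{-3q^\beta/2})$ has degree at most $q^{b+5}$ and does not depend on $W$. Suppose that \eqref{eq:LDT} holds and $\omega\cdot k\in\cR_q$. By Lemma~\ref{lem:roots}, $P(\omega,\cdot)$ is not identically zero and has a real zero within $\eta_q$ of $\omega\cdot k$.

This zero lies in a small fixed set. Indeed, at $\sigma\in\cR_q$ the diagonal part of $\cL(\sigma)$ on $Q_q$ has an eigenvalue of size $O(\eps)$. So $\sigma+\mu\cdot l$ is within $C\eps q$ of $\Sigma$ for some $l\in Q_q$. The zero therefore lies in one of at most $q^{b+3}$ intervals of length $C\eps q$, which do not depend on $\omega$ or $W$.

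Group the sites $k$ according to an index $i$ with $|k_i|=|k|$. Apply Lemma~\ref{lem:steep} with $t=\omega_i$ and the other coordinates fixed. By Fubini's theorem, the frequencies for which such a zero exists occupy a proportion at most
\[
 Cq^{4b+18}\,\frac{\eps q+L_q^b\eta_q}{hK}\le q^{-3}
\]
of the cube. For $q=q_0$ the last inequality uses $h\ge c\eps$ and $K=q^A$. For $q>q_0$ it uses $hK\ge\exp((q-1)^{\beta/5}-q^{\beta/10})$. We remove these frequencies as well.
\end{proof}

\section{KAM construction}

\subsection{The first approximation}
Put $u(t)=\sqrt\eps\,U(\omega t)$ and $f_\eps(U)=\eps^{-1/2}f(\sqrt\eps\,U)=\eps\kappa U^3+O(\eps^2)$. We seek an even function $U=\sum_kU_ke^{ik\cdot\theta}$ with
\[
 F(U):=(\omega\cdot\partial_\theta)^2U+HU+f_\eps(U)=0 .
\]
The linearization of $F$ at $U$ is $\cL(0)$ with $W=f'_\eps(U)$. We use the norm $\norm U_\sharp=\sum_ke^{2|k|^{1/8}}\norm{U_k}_{\cD}$. It controls the algebra norm $\norm\cdot_*$, by Proposition~\ref{prop:operator}.

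For $\alpha\in\mathbb C^b$ let $U_{[\alpha]}=\sum_i\alpha_i\phi_{n_i}\cos\theta_i$. For $\omega=\omega(I)$ put $a_i(\omega)=(I_i/\eps)^{1/2}$. These functions extend holomorphically, bounded above and below, to the complex $2h_0$-neighborhood of $\cO$, where $h_0=c\eps$. We fix $C_*$ so that $(\omega,f_\eps'(U))$ is admissible on this neighborhood whenever $U$ is even and $\norm{U-U_{[a]}}_\sharp\le1$. The modes $(k,n)=(\pm\se_i,n_i)$ are called tangential, and all others normal.

\begin{lemma}\label{lem:first}
There is an even $U^0(\omega)$, with Fourier support in $Q_{K_0}$, which is holomorphic on the $2h_0$-neighborhood of $\cO$, is real for real $\omega$, and satisfies
\[
 \norm{U^0-U_{[a]}}_\sharp\le C\eps,\qquad\norm{F(U^0)}\le e^{-K_0}.
\]
\end{lemma}

\begin{proof}
We solve the projection of $F(U_{[\alpha]}+V)=0$ onto $Q_{K_0}$, with $V$ even and normal, in the norm $\sum_ke^{|k|}\norm{V_k}_\cD$. By \eqref{eq:mel1} and $\eps K_0^{b+8}\le\eps^{9/10}$, the operators $H-(\omega\cdot k)^2$, $|k|\le K_0$, have inverses on the normal modes, of norm $O(\langle k\rangle^{b+7})$ from $L^2$ to $\cD$. The normal equation is thus a fixed point problem for a contraction. Since $U_{[\alpha]}^3$ is supported in $Q_3$, its solution is $V(\omega,\alpha)=O(\eps)$. It is holomorphic in $(\omega,\alpha)$.

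By \eqref{eq:twist}, the coefficient of $\phi_{n_i}\cos\theta_i$ in $\kappa U_{[\alpha]}^3$ is $\alpha_i(\mathcal A_J\alpha^2)_i$, where $\alpha^2=(\alpha_i^2)_{i\le b}$. The tangential equations become
\[
 \alpha_i\bigl(\mathcal A_J(\alpha^2-a^2)\bigr)_i=O(\eps).
\]
At $\alpha=a$ the left side has the invertible Jacobian $\mathcal J=2\diag(a)\mathcal A_J\diag(a)$. The implicit function theorem gives a holomorphic solution $\alpha=a+O(\eps)$. For $U^0=U_{[\alpha]}+V$, the error $F(U^0)$ is the part of $f_\eps(U^0)$ outside $Q_{K_0}$, which is at most $e^{-K_0}$.
\end{proof}

\begin{lemma}\label{lem:central}
Let $\omega\in\cO$, let $U$ be real and even with $\norm{U-U_{[a]}}_\sharp\le C\eps$, and let $W=f'_\eps(U)$. Then every site of $Q_{K_0}$ is $(K_0^{1/4},\eps^{-2})$-regular at $\sigma=0$, with one restriction: at the sites $\pm\se_i$, inequality \eqref{eq:regular} is asserted only when $v_{\se_{i'}}=v_{-\se_{i'}}$ for all $i'$.
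\end{lemma}

\begin{proof}
Let $v^\perp$ be the normal part of $v$. By \eqref{eq:mel1},
\[
 \norm{v_k^\perp}\le\eps^{-1/2}\norm{(\cL v)_k}+\eps^{1/2}\norm v_\infty,\qquad|k|\le K_0 .
\]
This settles the sites $k\ne\pm\se_i$. For the others, write $v=U_{[x]}+v^\perp$ and let $\Phi$ be the maximum in \eqref{eq:regular}. The tangential part of $\cL U_{[x]}$ has coordinates $\eps(\mathcal J+O(\eps))x$. The tangential part of $\cL v^\perp$ comes only from $W$, and is at most
\[
 C\eps\Bigl(\max_{|k|\le K_0^{1/5}}\norm{v_k^\perp}+\eps\norm v_\infty\Bigr).
\]
Hence $|x|\le C\eps^{-1}\Phi+C\eps^{1/2}\norm v_\infty$, which completes the proof.
\end{proof}

The restriction does not affect Lemma~\ref{lem:decay} for even $v$. Indeed, truncating $v$ to a large cube about $\pm\se_i$ preserves the equalities $v_{\se_{i'}}=v_{-\se_{i'}}$.

\subsection{The Newton scheme and proof of the main theorem}
The Newton correction is defined by least squares. This avoids estimates near the boundary of the truncation box.

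\begin{proof}[Proof of Theorem~\ref{thm:main}]
\textit{Step 1: the inductive statement.}
Put $K_\nu=4^\nu K_0$, and $h_\nu=\exp(-K_\nu^{\beta/100})$ for $\nu\ge1$. Let $\cO_0$ be the set of Diophantine points of $\cO$. We construct decreasing Borel sets $\cO_\nu$ and even functions $U^\nu(\omega)$ supported in $Q_{K_\nu}$. They will be holomorphic on the $h_\nu$-neighborhood of $\cO_\nu$ and real for real $\omega$, and they will satisfy there
\begin{gather}
 \norm{F(U^\nu)}\le e^{-3K_\nu^{1/8}},\label{eq:ind1}\\
 \norm{U^\nu-U^{\nu-1}}_\sharp+\norm{\partial_\omega(U^\nu-U^{\nu-1})}_\sharp\le e^{-K_{\nu-1}^{1/8}/2}\qquad(\nu\ge1).\label{eq:ind2}
\end{gather}
Lemma~\ref{lem:first} provides $U^0$. Put $W^\nu=f'_\eps(U^\nu)$. By \eqref{eq:ind2} and Cauchy's estimate for $U^0$, the pair $(\omega,W^\nu)$ is admissible and $\norm{\partial_\omega W^\nu}_*\le C$, uniformly in $\nu$.

\step{Step 2: regularity of all sites in the next box.}
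Suppose that the construction has reached step $\nu$, and write $K=K_\nu$. For a scale $q$, let $\nu(q)$ be the least index with $K_{\nu(q)}\ge q^9$. Then $\nu(q_0)=0$ and $h_{\nu(q)}\ge e^{-q^{\beta/10}}$. For each $q$ with $\nu(q)=\nu$, let $\mathcal E_q$ be given by Proposition~\ref{prop:exclusion} with $\cO'=\cO_\nu$, $h=h_\nu$ and $W^{[q]}=W^\nu$. Set
\[
 \cO_{\nu+1}=\cO_\nu\setminus\bigcup_{\nu(q)=\nu}\mathcal E_q .
\]

Let $\omega\in\cO_{\nu+1}$. For $q_0\le q\le K^{1/9}$ we have $\nu(q)\le\nu$, and \eqref{eq:ind2} gives $\norm{W^\nu-W^{\nu(q)}}_*\le e^{-q}$. By Proposition~\ref{prop:exclusion}, the pair $(\omega,W^\nu)$ satisfies \eqref{eq:H} at all these scales. Proposition~\ref{prop:MSA} therefore applies, and in particular \eqref{eq:LDT} holds. The second conclusion of Proposition~\ref{prop:exclusion} now gives $\omega\cdot k\notin\cR_{q(k)}$ for $K_0<|k|\le4K$. By Proposition~\ref{prop:MSA}(I) and Lemma~\ref{lem:central},
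\begin{equation}\label{eq:allregular}
 \text{every site of $Q_{4K}$ is $\bigl(K^{1/4},e^{(4K)^{2/A}}\bigr)$-regular at $\sigma=0$,}
\end{equation}
with the restriction at $\pm\se_i$ described above.

\step{Step 3: the correction.}
Let $\sL$ be $\cL(0)$, with $W=W^\nu$, regarded as a bounded operator from the even part of $\ell^2(Q_{4K};\cD)$ to the even part of $\ell^2(\Z^b;L^2)$. Both spaces are complexifications of real Hilbert spaces, which defines the transpose. Put $\Gamma=\exp(K^{3/A})$. For $\omega\in\cO_{\nu+1}$, \eqref{eq:allregular} and the bound $\norm{Hv_k}\le\norm{(\cL v)_k}+CK^2\norm v_\infty$ give $\norm v_{\ell^2\cD}\le\Gamma\norm{\sL v}$.

The norms of $\sL$ and $\partial_\omega\sL$ are $O(K^2)$, and $h_{\nu+1}\le\Gamma^{-3}$. So on the complex $2h_{\nu+1}$-neighborhood of $\cO_{\nu+1}$ we have $\norm{(\sL\tp\sL)^{-1}}\le2\Gamma^2$. On this neighborhood \eqref{eq:allregular} also persists, with $2/3$ in place of $1/2$ in \eqref{eq:regular}. Define
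\[
 v=-(\sL\tp\sL)^{-1}\sL\tp F(U^\nu),\qquad U^{\nu+1}=U^\nu+v .
\]
The function $v$ is holomorphic and real for real $\omega$, and
\[
 \sum_k\norm{v_k}_\cD\le\Gamma^3e^{-3K^{1/8}} .
\]
Since $3-2\cdot4^{1/8}>3/5$, this bound and Cauchy's estimate give \eqref{eq:ind2} at step $\nu+1$.

\step{Step 4: the new error.}
We have $F(U^\nu)+\sL v=\mathsf PF(U^\nu)$, where $\mathsf P=1-\sL(\sL\tp\sL)^{-1}\sL\tp$. This operator satisfies $\mathsf P\tp=\mathsf P$, $\sL\tp\mathsf P=0$ and $\norm{\mathsf P}\le\Gamma^3$.

Let $y$ be in the range of $\mathsf P$. Then $y$ is even and $\sL\tp y=0$. Since $\cL(0)$ is symmetric and preserves parity, and $H$ is self-adjoint, we get $y_k\in\cD$ and $(\cL(0)y)_k=0$ for all $k\in Q_{4K}$. Lemma~\ref{lem:decay} with $d=K/2$ gives $\norm{y_k}\le e^{-(K/2)^{1/8}}\norm y$ on $Q_{3K}$. Taking transposes,
\[
 \norm{\mathsf P1_{Q_{3K}}}=\norm{1_{Q_{3K}}\mathsf P}\le\Gamma^4e^{-(K/2)^{1/8}} .
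\]

On $Q_K$ we have $K^{-7/8}|k|\le|k|^{1/8}$. Thus $U^\nu$ is bounded in the algebra with weight $\exp(2K^{-7/8}|k|)$, and the part of $F(U^\nu)$ outside $Q_{3K}$ is at most $e^{-6K^{1/8}}$. Adding the quadratic Taylor remainder, we obtain
\[
 \norm{F(U^{\nu+1})}\le\Gamma^4e^{-(3+2^{-1/8})K^{1/8}}+\Gamma^7e^{-6K^{1/8}}\le e^{-3(4K)^{1/8}},
\]
because $3+2^{-1/8}>3.9$ and $3\cdot4^{1/8}<3.6$. This is \eqref{eq:ind1} at step $\nu+1$.

\step{Step 5: the limit and the measure estimate.}
For $\omega\in\cO_\infty=\bigcap_\nu\cO_\nu$, the functions $U^\nu$ converge in $\norm\cdot_\sharp$ to a real solution of $F(U)=0$ with $\norm{U-U_{[a]}}_\sharp\le C\eps$. Moreover
\[
 |\cO\setminus\cO_\infty|\le C\eps^{b+1}+\eps^b\sum_{q\ge q_0}q^{-2}\le C\eps^{b+\delta}.
\]
Take for $\Pi^*_\eps$ a compact subset of $\{I\in\Pi_\eps:\omega(I)\in\cO_\infty\}$ satisfying \eqref{eq:measure}. It is nowhere dense by \eqref{eq:quad}. Put $u_I=\sqrt\eps\,U$. Then $u_I$ has the stated expansion, and $u_I(\theta+\omega t)$ solves \eqref{eq:NLW}.

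Finally, the map $\theta\mapsto(U,\omega\cdot\partial_\theta U)\in\cD\times\cD$ is $O(\eps)$-close in $C^1$ to the corresponding map for $U_{[a]}$. The latter is an embedding, uniformly for $a\in[1,\sqrt2]^b$. So the former is an embedding too, and the proof is complete.
\end{proof}

\section{Discussion}

\paragraph{Thresholds and stability.}
The threshold $\eps_0$ depends on the realization through the twist, the Diophantine constants, and the scale from which the estimates of Sections 2 and 4 hold. We give no bound on its distribution. The construction inverts the linearized operator without reducing it to constant coefficients, so it does not decide linear stability. When $H$ has negative eigenvalues, the zero solution is itself linearly unstable.

\paragraph{The Schr\"odinger equation.}
Theorem~\ref{thm:main} is the two-dimensional counterpart of the existence theorem of \cite{DJY2}. The corresponding extension of \cite{DJY1} is not proved here. Theorem~\ref{thm:nondeg} and Proposition~\ref{prop:wegner} concern $H$ alone and remain available. What fails is Lemma~\ref{lem:links}. For the Schr\"odinger equation $E_k$ is affine in $k$, and one pair of nearby points on a shell links every site in a neighborhood of a hyperplane. A different argument is needed in such slabs.

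\paragraph{Other geometries.}
We used the arithmetic of the square torus through the divisor bound, which makes a thin shell contain few lattice points. On $\T^3$, a shell of radius $N$ and unit width in energy typically contains about $N$ points, and the proofs of Propositions \ref{prop:shell} and \ref{prop:wegner} do not carry over. That case remains open, as does the case of general surfaces.

\end{document}
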